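# Random hypersurfaces of large degree over a global function field

Claude

*Autonomous unpublished manuscript*

*Résumé.* Soit $K$ un corps global de caractéristique $p$, de corps des constantes quelconque. Pour $d$ assez grand par rapport à $n$ et $p$, on donne une formule asymptotique pour le nombre d'hypersurfaces de degré $d$ dans $\mathbf P^n_K$, de hauteur bornée, qui ont un point rationnel. Elles sont de densité nulle, comme le prédit la conjecture de Poonen et Voloch. Une proportion strictement positive des hypersurfaces lisses de degré $d$ sont donc des contre-exemples au principe de Hasse.

*Summary.* Let $K$ be a global field of characteristic $p$, with any field of constants. For $d$ large in terms of $n$ and $p$, we give an asymptotic formula for the number of hypersurfaces of degree $d$ in $\mathbf P^n_K$, of bounded height, which have a rational point. They have density zero, as the conjecture of Poonen and Voloch predicts. Hence a positive proportion of the smooth hypersurfaces of degree $d$ are counterexamples to the Hasse principle.

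## §1. Introduction

Fix an integer $n\ge 2$ and a global field $K$.

By adding up, over the points of $\mathbf P^n(K)$, the chance that a random form vanishes at that point, Poonen and Voloch [P/V04] arrived at the following conjecture. They state it over $\mathbf Q$, and the heuristic is the same over any global field.

**Conjecture.** *Let $d>n+1$. When the hypersurfaces of degree $d$ in $\mathbf P^n_K$ are ordered by the height of their coefficients, those with a $K$-rational point have density zero.*

A positive proportion of these hypersurfaces have points in all completions of $K$, so the conjecture predicts many failures of the Hasse principle. Over $\mathbf Q$, smooth hypersurfaces of dimension at least 3 which fail the Hasse principle were obtained by Sarnak and Wang [S/W95] and by Poonen [P01], assuming conjectures of Lang. Over a global function field, Kebekus, Pereira and Smeets [K/P/S22] constructed unconditionally a simply connected fourfold whose lack of rational points is not explained by the Brauer–Manin obstruction. Over function fields of complex curves, Mourougane [Mo12] showed that the sections of suitably general families of hypersurfaces of large degree are not Zariski dense. In the opposite range $d\le n$, the Hasse principle holds for almost all hypersurfaces over $\mathbf Q$ (Browning, Le Boudec and Sawin [B/L/S23]; for cubic surfaces see Browning and Zanoli [B/Z26]).

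We prove the conjecture over every global function field, for all $d$ beyond a bound depending only on $n$ and the characteristic. In fact we show that the heuristic sum is the true main term (Theorem 7). Section 2 studies the number of linear conditions which a point imposes on forms of bounded height. Section 3 bounds the heights of the solutions of certain systems of equations in terms of that number. In section 4 we differentiate the equation of a hypersurface to obtain such a system, and carry out the count. Section 5 deals with the Hasse principle.

From now on $K$ is the function field of a smooth, projective, geometrically integral curve $C$ of genus $g$ over a finite field $\mathbf F$ with $q$ elements, of characteristic $p$. For a divisor $D$ on $C$, put $L(D)=H^0(C,\mathcal O(D))\subset K$. Let $R_e$ be the space of forms of degree $e$ in $\mathbf F_p[X_0,\dots,X_n]$. Thus $L(D)\otimes R_e$ is the $\mathbf F$-vector space of forms of degree $e$ with coefficients in $L(D)$.

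A point $x\in\mathbf P^n(K)$ extends to a morphism $C\to \mathbf P^n$. Let $M_x$ be the pull-back of $\mathcal O(1)$, and put $h(x)=\deg M_x$. Since $\mathrm{Pic}^0(C)$ is finite, there are $O(q^{(n+1)h})$ points of height $h$. The series
$$Z(d)=\sum_{x\in \mathbf P^n(K)}q^{-d\,h(x)}$$
therefore converges for $d>n+1$.

We shall use the following standard bound, which follows from Bézout's theorem by induction on $e$.

$(*)$ A closed subset of affine space of dimension $e$ has $O(|\Sigma|^e)$ points with all coordinates in a given finite set $\Sigma$. The constant depends only on the sum of the degrees of its components.

## §2. The conditions imposed by a point

Let $x\in\mathbf P^n(K)$, with chosen coordinates. Write $\rho(D,e,x)$ for the rank of the $\mathbf F$-linear map
$$L(D)\otimes R_e\to K,\qquad f\mapsto f(x).$$
The proportion of forms in $L(D)\otimes R_e$ which vanish at $x$ is $q^{-\rho(D,e,x)}$.

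This map is obtained from the surjection $R_e\otimes\mathcal O_C\to M_x^{e}$ by twisting by $D$ and taking global sections. So its rank is independent of the coordinates, and depends on $D$ only through its class. For $D\le D'$ we have
$$\rho(D',e,x)\le \rho(D,e,x)+\deg(D'-D)\dim R_e. \tag{1}$$

For points of small height, the base-point-free pencil trick gives the exact value.

**Lemma 1.** *If $e\geq 1$ and $\deg D-h(x)>2g-2$, then*
$$\rho(D,e,x)=\deg D+e\,h(x)+1-g.$$

*Proof.* We may extend the constants to $\overline{\mathbf F}$. Two suitable linear combinations of the coordinates then generate $M_x$. They give an exact sequence
$$0\to (M_x^{-1})^{\oplus e}\to \mathrm{Sym}^e(\mathcal O_C^2)\to M_x^e\to 0 .$$
As $H^1(C,M_x^{-1}(D))=0$, evaluation maps onto $H^0(C,M_x^e(D))$. Riemann–Roch gives the dimension of this space. QED

The next statement is a weak form of Macaulay's bound on the growth of Hilbert functions [Ma27].

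**Lemma 2.** *For $1\le \delta\le E$, one has $\rho(D,E,x)\le (E/\delta)^n\rho(D,\delta,x)$ and $\dim R_E\le (E/\delta)^n\dim R_\delta$.*

*Proof.* We have $\dim R_E/\dim R_\delta=\prod_{i=1}^n (E+i)/(\delta+i)\le (E/\delta)^n$. It is thus enough to show that $\rho(D,e,x)/\dim R_e$ does not increase with $e$.

The function $e\mapsto\rho(D,e,x)$ is the Hilbert function of a graded $\mathbf F[X_0,\dots,X_n]$-module generated in degree 0, on which $X_i$ acts as multiplication by $x_i$. Filtering this module, we reduce to the Hilbert function $a_e$ of the quotient by a homogeneous ideal.

The monomials outside the initial ideal form a basis of that quotient, and this basis is closed under division. Sum the exponent of $X_i$ in $\nu$ over all $i$ and all basis monomials $\nu$ of degree $e+1$. The result is $(e+1)a_{e+1}$. In each nonzero term, $\nu=X_i\mu$ for a basis monomial $\mu$ of degree $e$, and the term is one more than the exponent of $X_i$ in $\mu$. Hence $(e+1)a_{e+1}\le (e+n+1)a_e$. Since $\dim R_{e+1}/\dim R_e=(e+n+1)/(e+1)$, this is what we need. QED

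**Lemma 3.** *The surjection $R_E\otimes\mathcal O_C\to M_x^E$ factors through a locally free quotient $Q$ of $R_E\otimes \mathcal O_C$ such that*
$$\deg Q(D)\le \rho(D,E,x)+g\dim R_E .$$

*Proof.* Let $\Lambda$ be the kernel of the surjection. Let $\Lambda'\subset\Lambda$ be the subbundle such that $\Lambda'(D)$ is the saturation of the subsheaf generated by $H^0(C,\Lambda(D))$. Put $Q=(R_E\otimes\mathcal O_C)/\Lambda'$. It is locally free, being an extension of $M_x^E$ by $\Lambda/\Lambda'$.

The bundle $\Lambda'(D)$ contains a trivial subsheaf of the same rank, and the quotient has length $\deg\Lambda'(D)$. Therefore
$$h^0(\Lambda(D))=h^0(\Lambda'(D))\le \deg\Lambda'(D)+\dim R_E .$$
It follows that
$$\rho(D,E,x)\ge(\deg D+1-g)\dim R_E-h^0(\Lambda(D))\ge \deg Q(D)-g\dim R_E. $$
QED

## §3. A height inequality for systems of $n$ forms

In this section we fix:

- a finite-dimensional $\mathbf F_p$-vector space $V$, with a basis;
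- a closed subvariety $G$ of the Grassmannian of $n$-dimensional subspaces of $V$;
- an integer $\delta_0>\dim G$.

Let $\mathcal U$ be the tautological subbundle on $G$, and let $\mathcal O_G(1)=\det\mathcal U^\vee$. Write $\mathcal O(a,b)$ for $\mathcal O_G(a)\boxtimes\mathcal O(b)$ on $G\times\mathbf P^n$.

For $\delta\ge1$, let $A_\delta$ be the affine space over $\mathbf F_p$ of linear maps $\Phi:V\to R_\delta$. A point $\Phi$ of $A_\delta$ defines a homomorphism $\mathcal U\to\mathcal O(0,\delta)$. Its zero scheme is
$$Y_\Phi=\{(U,w)\in G\times\mathbf P^n:\ \Phi(u)(w)=0\text{ for all }u\in U\}.$$

The proof of the next theorem uses an idea of Brotbek and Darondeau ([Br/D18], [Br17]; see also Xie [X18]). One substitutes $r$-th powers in a family of zero-dimensional complete intersections, and then deforms. What we need in addition is that the integer $c$ does not depend on $r$.

**Theorem 4.** *There is an integer $c\ge1$ with the following property. Put $S=H^0(G,\mathcal O_G(c))$ and $S'=H^0(G,\mathcal U(c))$. Let $r\geq 1$ and $\delta=r\delta_0$. Then there is a closed subset $B_r\subset A_\delta$, of codimension at least $\delta_0+1-\dim G$, such that for any field $k\supset\mathbf F_p$ and any $\Phi\in A_\delta(k)$ not on $B_r$:*

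*(i) the restriction of $\mathcal O(c,-r)$ to $Y_\Phi$ is generated by its global sections;*

*(ii) for every $a\ge n\delta$, the natural sequence*
$$S'\otimes R_{a-\delta}\otimes k\xrightarrow{\ \Phi_*\ } S\otimes R_a\otimes k\to H^0(Y_\Phi,\mathcal O(c,a))\to0$$
*is exact.*

*Proof.* Let $A^\circ_\delta\subset A_\delta$ be the open set of those $\Phi$ for which $Y_\Phi\to G$ is finite. We first bound its complement, by a familiar argument (compare [Be11]).

Suppose that forms $f_1,\dots,f_n$ of degree $\delta$ have infinitely many common geometric zeros in $\mathbf P^n$. Then some $f_i$ vanishes on a positive-dimensional component of $f_1=\dots=f_{i-1}=0$. Such a component imposes at least $\delta+1$ conditions on $f_i$, because any $\delta+1$ distinct points do. So these $n$-tuples have codimension at least $\delta+1$. For each $U$, the restriction map $A_\delta\to\mathrm{Hom}(U,R_\delta)$ is a linear surjection. Hence the complement of $A_\delta^\circ$ has codimension at least $\delta+1-\dim G$.

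Over each point of $A_\delta^\circ\times G$, the $n$ equations form a regular sequence on $\mathbf P^n$. The universal family of the $Y_\Phi$ is therefore finite and flat over $A_\delta^\circ\times G$. Moreover, for $\Phi\in A^\circ_\delta$, the Koszul complex with terms $\bigwedge^j\mathcal U\boxtimes\mathcal O(-j\delta)$, $0\le j\le n$, resolves $\mathcal O_{Y_\Phi}$.

In particular $\mathcal O(1,0)$ is relatively ample on the universal family over $A^\circ_{\delta_0}$. By Serre's theorems and base change, we may choose $c\geq1$ such that:

(a) $H^i(G,\bigwedge^j\mathcal U\otimes\mathcal O_G(c))=0$ for all $i>0$ and all $j$;

(b) for each geometric point $\Phi_0$ of $A^\circ_{\delta_0}$, the bundle $\mathcal O(c,-1)$ on $Y_{\Phi_0}$ is generated by its sections, and $H^i(Y_{\Phi_0},\mathcal O(c,-l))=0$ for $i>0$ and $1\le l\le n+1$.

By (a), when $a\ge n\delta$ the terms of the Koszul complex twisted by $\mathcal O(c,a)$ have no higher cohomology. Thus (ii) holds on all of $A_\delta^\circ$.

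Let $\Omega\subset A_\delta^\circ$ be the set where $\mathcal O(c,-r)$ has no higher cohomology on $Y_\Phi$ and is generated by its sections. It is open, by flatness and base change. Let $B_r$ be its complement in $A_\delta$. It remains to bound the codimension of $B_r$.

The substitution $X_i\mapsto X_i^r$ embeds $A_{\delta_0}$ as a linear subspace of $A_\delta$. If $\Phi$ comes from $\Phi_0\in A^\circ_{\delta_0}$, then $Y_\Phi$ is the inverse image of $Y_{\Phi_0}$ under the finite flat map $\pi:\mathbf P^n\to\mathbf P^n$ which raises the coordinates to the $r$-th power. We have $\pi^*\mathcal O(1)=\mathcal O(r)$. The monomials with all exponents less than $r$ show that $\pi_*\mathcal O$ is a sum of line bundles $\mathcal O(-l)$ with $0\le l\le n$. By (b) and the projection formula, $\Phi$ lies in $\Omega$.

Thus $B_r\cap A_{\delta_0}$ has codimension at least $\delta_0+1-\dim G$ in $A_{\delta_0}$. Now $B_r$ is a cone, so each of its components meets $A_{\delta_0}$ at the origin. By the dimension inequality for intersections in affine space, each component has at least that codimension in $A_\delta$. QED

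For $U\in G(K)$, let $h(U)$ be the degree of the pull-back of $\mathcal O_G(1)$ to $C$. The following inequality is the main step of the paper.

**Theorem 5.** *There is a constant $\kappa>0$, depending only on $V$, $G$ and $\delta_0$, with the following property. Let $r\geq1$ and $\delta=r\delta_0$. Let $D$ be an effective divisor on $C$, and let $\Phi\in A_\delta(K)$ have its coordinates in $L(D)$ and lie outside $B_r$. Then every $(U,w)\in Y_\Phi(K)$ satisfies*
$$r\,h(w)\le c\,h(U)+\kappa\,\big(\rho(D,\delta,w)+g\dim R_\delta\big).$$

*Proof.* Put $e=n\delta$ and $E=2e+r$, so that $E\le 3n\delta$. Put $b=(n+1)^2\dim S$, which does not depend on $r$. Consider the $\mathbf F_p$-vector spaces
$$W_1=(S\otimes R_e)^{n+1}\oplus(S'\otimes R_{E-\delta})^{(n+1)^2},\qquad W_2=(S\otimes R_E)^{(n+1)^2}=R_E^{\,b},$$
and the $K$-linear map $\Psi:W_1\otimes K\to W_2\otimes K$ given by
$$\big((\sigma_i),(\tau_{ij})\big)\mapsto\big(\sigma_iX_j^{e+r}-\sigma_jX_i^{e+r}-\Phi_*\tau_{ij}\big)_{0\le i,j\le n}.$$
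Its matrix has entries in $L(D)$. It therefore defines a homomorphism $W_1\otimes\mathcal O_C\to W_2\otimes\mathcal O_C(D)$.

Let $Q$ be the quotient of $R_E\otimes\mathcal O_C$ which Lemma 3 attaches to $w$ and $D$. Let $\mathcal S$ be the kernel of the composite map
$$W_1\otimes\mathcal O_C\to Q(D)^{b}.$$
The bundle $Q(D)^b$ is generically generated by global sections, so all its coherent quotients have nonnegative degree. The image of the composite map thus has degree at most $b\deg Q(D)$, and
$$\deg\mathcal S\ge-b\deg Q(D). \tag{2}$$

Let $\mathcal A$ be the pull-back of $\mathcal O_G(1)$ to $C$ by $U$. Regard the coordinates $w_i$ as sections of $M_w$. Let $((\sigma_i),(\tau_{ij}))$ be a local section of $\mathcal S$. Evaluation at $w$ factors through $Q$, and $\Phi_*\tau_{ij}$ vanishes at the point $(U,w)$ of $Y_\Phi$. So the local sections $\sigma_i(U,w)$ of $\mathcal A^c\otimes M_w^e$ satisfy
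$$\sigma_i(U,w)\,w_j^{e+r}=\sigma_j(U,w)\,w_i^{e+r}.$$
The $w_i$ have no common zero on $C$. The quotients $\sigma_i(U,w)/w_i^{e+r}$ therefore glue, and we obtain a homomorphism
$$\theta:\mathcal S\to\mathcal A^c\otimes M_w^{-r}.$$

This homomorphism is not zero. By Theorem 4 (i), some section $\sigma$ of $\mathcal O(c,-r)$ on $Y_\Phi$ does not vanish at $(U,w)$. By (ii) with $a=e$, each $\sigma X_i^{e+r}$ lifts to an element $\sigma_i$ of $S\otimes R_e\otimes K$. By (ii) with $a=E$, there are $\tau_{ij}$ such that $((\sigma_i),(\tau_{ij}))$ lies in the kernel of $\Psi$. This element belongs to the generic fibre of $\mathcal S$, and $\theta$ sends it to $\sigma(U,w)\neq0$.

The kernel of $\theta$ is a subsheaf of a trivial bundle, so its degree is at most $0$. Together with (2), this gives
$$c\,h(U)-r\,h(w)\ \ge\ \deg(\operatorname{im}\theta)\ \ge\ \deg\mathcal S\ \ge\ -b\deg Q(D).$$
By Lemmas 3 and 2,
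$$\deg Q(D)\le(3n)^n\big(\rho(D,\delta,w)+g\dim R_\delta\big).$$
We may take $\kappa=(3n)^nb$. QED

**Remark.** Taking $Q=R_E\otimes\mathcal O_C$ in this proof would only bound $h(w)$ in terms of $h(U)$ and $\deg D$. That would not be enough for the count below, because a point of large height may impose few conditions. A point on a line defined over $\mathbf F$, for instance, imposes at most $(\delta+1)\dim L(D)$ of them.

## §4. Counting hypersurfaces with a rational point

In this section and the next, $D$ is a divisor on $C$ whose degree $H$ tends to infinity. Implied constants may depend on $K$, $n$ and $d$. They do not depend on $D$, on the form, or on the point.

**Theorem 6.** *There is an integer $d_0\ge n+4$, depending only on $n$ and $p$, such that the following holds for all $d\ge d_0$. Outside a subset of $L(D)\otimes R_d$ of proportion $O(q^{-2H})$, every zero $x\in\mathbf P^n(K)$ of a form $f$ satisfies*
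$$\rho(D,d,x)\ge(n+3)\,h(x)-O(1).$$

*Proof.* We begin by choosing the data of §3. Let $N$ be the least power of $p$ with $N\ge n$, and put $\delta_0=n^2+n+2N$. Every large $d$ can be written as
$$d=m+N\delta,\qquad \delta=r\delta_0,\qquad (n+1)N\le m<(n+1)N+N\delta_0 ,$$
with $r\geq 1$. Let $V$ have a basis $e_{I,j}$, indexed by the monomials $X^I$ of degree $m$ and the integers $0\le j<N$.

Let $k\supset\mathbf F_p$ be a field, let $t_0\in k$, and let $\xi\in(k[s]/(s^n))^{n+1}$ with $\xi(0)\ne0$. Consider the $n$ coefficients, with respect to $s$, of
$$\sum_{I,j}\xi^I\,(t_0+s)^j\,e_{I,j}\ \in\ V\otimes k[s]/(s^n).$$
They are linearly independent, because some $\xi^I$ is a unit and the $(t_0+s)^j$ span $k[s]/(s^n)$. Taking their span defines a morphism from an open subset of $\mathbf A^{n^2+n+1}$ to the Grassmannian. Let $G$ be the closure of its image. Then
$$\delta_0+1-\dim G\ge2N.$$

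Theorems 4 and 5 supply $c$ and $\kappa$ for each of the finitely many values of $m$. We choose $d_0\geq n+4$ so that $d\ge d_0$ implies
$$rN-cnm\ge(n+3)\kappa. \tag{3}$$
This choice depends only on $n$ and $p$.

Next we normalise $D$. Fix $t\in K$ which is not a $p$-th power, and let $D_\infty$ be its divisor of poles. The statement depends only on the class of $D$. We may therefore assume that $D=aND_\infty+D_0$, where $a\geq0$ and $D_0$ belongs to a fixed finite set of divisors.

Each $y\in K$ can be written uniquely as
$$y=\sum_{j=0}^{N-1}t^j\lambda_j(y)^N,\qquad \lambda_j(y)\in K,$$
and $\lambda_j(z^Ny)=z\lambda_j(y)$. The direct image of $\mathcal O(D_0)$ under the $N$-th power Frobenius map is coherent. Hence there is a fixed effective divisor $D_1$, with $ND_1\ge D_0$, such that each $\lambda_j$ maps $\mathcal O(D_0)$ into $\mathcal O(D_1)$. Then $\lambda_j$ maps $L(D)$ into $L(aD_\infty+D_1)$. Put
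$$\Sigma=\{z^N: z\in L(aD_\infty+D_1)\},\qquad D'=N(aD_\infty+D_1).$$
The divisor $D'$ is effective, $D'\ge D$, and $\deg(D'-D)=O(1)$. Moreover $\Sigma\subset L(D')\cap K^N$, where $K^N$ is the subfield of $N$-th powers, and $|\Sigma|=q^{H/N+O(1)}$.

We now define the exceptional set. Consider the families $(f_I)$ of forms $f_I\in L(D)\otimes R_\delta$, indexed by the monomials of degree $m$. The linear map
$$(f_I)\mapsto f=\sum_IX^I f_I(X_0^N,\dots,X_n^N)$$
is onto $L(D)\otimes R_d$. Indeed, since $m\ge (n+1)N$, each monomial of degree $d$ is divisible by the $N$-th power of a monomial of degree $\delta$.

Write $f_I=\sum_jt^j\Phi_{I,j}$, where the forms $\Phi_{I,j}$ have coefficients in $\Sigma$. Define $\Phi\in A_\delta(K)$ by $\Phi(e_{I,j})=\Phi_{I,j}$. Distinct families give distinct points $\Phi$. If $\nu=\dim A_\delta$, the number of families is $q^{(H+1-g)\nu/N}$, which is within a bounded factor of $|\Sigma|^\nu$. By $(*)$, the proportion of families with $\Phi$ on $B_r$ is
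$$O(|\Sigma|^{-2N})=O(q^{-2H}).$$
Call $f$ exceptional if every family above it has $\Phi$ on $B_r$. All fibres of the linear map have the same size, so the exceptional forms have proportion $O(q^{-2H})$.

Let $f$ be a form which is not exceptional, and choose a family above it with $\Phi$ outside $B_r$. Let $x\in\mathbf P^n(K)$ be a zero of $f$, and put $w=(x_0^N,\dots,x_n^N)$. Then
$$\sum_{I,j}x^It^j\,\Phi_{I,j}(w)=0,\qquad \Phi_{I,j}(w)\in K^N. \tag{4}$$

Let $\partial_i$ be the Hasse derivatives with respect to $t$. Thus $y\mapsto\sum_i\partial_i(y)s^i$ is a ring homomorphism $K\to K[[s]]$ which sends $t$ to $t+s$. For $i<N$, the map $\partial_i$ is $K^N$-linear. Applying $\partial_0,\dots,\partial_{n-1}$ to (4), we find that $\Phi(u)(w)=0$ for every $u$ in the span $U$ of the vectors
$$\sum_{I,j}\partial_i(x^It^j)\,e_{I,j},\qquad 0\le i<n.$$
This subspace $U$ is the point of $G(K)$ attached to $t_0=t$ and $\xi=\sum_i\partial_i(x)s^i$. So $(U,w)\in Y_\Phi(K)$.

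The height of $U$ is bounded by the usual Wronskian estimate (see [St/V86]). The functions $x^It^j$ generate a line bundle $\mathcal L$ on $C$ of degree $m\,h(x)+(N-1)\deg D_\infty$. Their jets give a generically surjective map from $V^\vee\otimes\mathcal O_C$ to the bundle of principal parts of $\mathcal L$ of order $n-1$. The image is the pull-back of $\mathcal U^\vee$ by $U$. Hence
$$h(U)\le n\deg\mathcal L+n(n-1)(g-1)=nm\,h(x)+O(1).$$

Finally choose $i$ with $x_i\ne0$. The forms $X_i^m\varphi(X_0^N,\dots,X_n^N)$, with $\varphi\in L(D)\otimes R_\delta$, show that $\rho(D,\delta,w)\le\rho(D,d,x)$. By (1),
$$\rho(D',\delta,w)\le\rho(D,d,x)+O(1).$$
Since $h(w)=N\,h(x)$, Theorem 5 applied to $D'$ gives
$$rN\,h(x)\le cnm\,h(x)+\kappa\,\rho(D,d,x)+O(1).$$
The theorem follows from (3). QED

The count is now elementary.

**Theorem 7.** *Let $K$ be any global function field of characteristic $p$. Let $n\ge2$ and $d\ge d_0(n,p)$. For a divisor $D$ of degree $H$, let $P(D)$ be the proportion of forms in $L(D)\otimes R_d$ which have a zero in $\mathbf P^n(K)$. Then, as $H\to\infty$,*
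$$P(D)=Z(d)\,q^{\,g-1-H}+O(q^{-2H}).$$
*In particular, the conjecture of §1 holds over $K$ in degree $d$.*

*Proof.* We first prove the upper bound. By Lemma 1, the forms vanishing at a given point $x$ with $h(x)\le H-2g+1$ have proportion $q^{g-1-H-d\,h(x)}$. Such points contribute at most $Z(d)q^{g-1-H}$.

The exceptional forms of Theorem 6 contribute $O(q^{-2H})$. Any other form with a zero vanishes at a point $x$ such that $h(x)>H-2g+1$ and $\rho(D,d,x)\ge(n+3)h(x)-O(1)$. These points contribute
$$O\Big(\sum_{h>H-2g+1}q^{(n+1)h}\,q^{-(n+3)h}\Big)=O(q^{-2H}).$$

For the lower bound, assume $H>6g$ and consider only the points of height at most $H/3$. Since $d\ge n+4$, Lemma 1 gives
$$\sum_{h(x)\le H/3}q^{-\rho(D,d,x)}=Z(d)\,q^{g-1-H}+O(q^{-2H}).$$

Let $x\ne y$ be two such points. Choose the coordinates of $x$ in $L(A)$, where $A$ is a divisor of degree $h(x)$. One of the linear forms $l=x_iX_j-x_jX_i$ does not vanish at $y$. The forms $l f'$, with $f'\in L(D-A)\otimes R_{d-1}$, belong to $L(D)\otimes R_d$ and vanish at $x$. So the number of conditions imposed by $x$ and $y$ together is at least
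$$\rho(D,d,x)+\rho(D-A,d-1,y)=2(H+1-g)+(d-1)\big(h(x)+h(y)\big),$$
again by Lemma 1. Summed over all pairs, the proportions of forms vanishing at both points come to at most $Z(d-1)^2q^{2(g-1-H)}$. Inclusion–exclusion completes the proof. QED

**Remark.** The same estimates show that the forms with two or more zeros in $\mathbf P^n(K)$ have proportion $O(q^{-2H})$. Thus almost every hypersurface which has a rational point has exactly one.

**Remark.** For $K=\mathbf F(t)$, the series $Z(d)$ is easily summed. Among the forms whose coefficients are polynomials of degree at most $H$, the proportion with a nontrivial zero is
$$\frac{q^{n+1}-1}{q-1}\cdot\frac{1-q^{1-d}}{1-q^{n+1-d}}\cdot q^{-H-1}+O(q^{-2H}).$$

## §5. Failure of the Hasse principle

Over $\mathbf Q$, local solubility was treated in [P/V04] by means of Ekedahl's sieve [E91]. The same method applies here, and we give the details.

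**Theorem 8.** *Let $K$ be any global function field of characteristic $p$. Let $n\ge2$ and $d\ge d_0(n,p)$. There is $\varepsilon>0$ such that, for every divisor $D$ of large enough degree, a proportion at least $\varepsilon$ of the forms in $L(D)\otimes R_d$ define a smooth hypersurface in $\mathbf P^n_K$ which has points in all completions of $K$ and no $K$-rational point.*

*Proof.* By $(*)$ and Theorem 7, the singular forms and the forms with a rational zero have proportion $O(q^{-H})$. It remains to bound from below the proportion of forms which have zeros everywhere locally.

Let $v$ be a closed point of $C$, with residue field $\mathbf F_v$. After choosing a local generator of $\mathcal O(D)$, we may reduce a form $f\in L(D)\otimes R_d$ modulo $v$. Call a form over $\mathbf F_v$ *good* if it has a nonsingular zero in $\mathbf P^n(\mathbf F_v)$. If the reduction of $f$ is good, then $f$ has a zero over $K_v$, by Hensel's lemma. Let $\beta_v$ be the proportion of good forms over $\mathbf F_v$. It is positive, since $X_0^{d-1}X_1$ is good.

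In the affine space of forms of degree $d$ over $\mathbf F_p$, let $\Gamma$ be the closed cone of those which factor over an algebraic closure. Its codimension is at least $\binom{d+n-1}{n-1}-n\ge2$. By the Lang–Weil estimates [L/W54], there is $T_0$ such that for $\deg v>T_0$ every form over $\mathbf F_v$ outside $\Gamma$ is good. Hence $1-\beta_v=O(q^{-2\deg v})$, and $\beta=\prod_v\beta_v$ is positive.

Fix $T\ge T_0$. For $H$ large, simultaneous reduction at all $v$ of degree at most $T$ is surjective. A proportion at least $\beta$ of the forms are therefore good at all these places.

If $T<\deg v\le H-2g+1$, reduction at $v$ is still surjective. The forms which reduce into $\Gamma$ at one of these places have proportion $O(\sum_{\deg v>T}q^{-2\deg v})=O(q^{-T})$.

There remain the places with $\deg v>H-2g+1$. The form $f_0=X_0^d+X_1^{d-1}X_2$ does not lie on $\Gamma$. Write $f=af_0+f'$, where $f'$ has no term in $X_0^d$. Since $\Gamma$ is a cone not containing $f_0$, it lies on a hypersurface whose equation is monic in $a$. Since $\Gamma$ has codimension at least 2, some nonzero homogeneous polynomial $\Delta$ in the coefficients of $f'$ also vanishes on $\Gamma$.

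By $(*)$, the forms with $\Delta(f')=0$ have proportion $O(q^{-H})$. Fix $f'$ with $\Delta(f')\ne0$. Then $\Delta(f')$ is a nonzero section of $\mathcal O((\deg\Delta)D)$, so it vanishes at only $O(1)$ of the places under consideration. If $f$ reduces into $\Gamma$ at such a place $v$, then $v$ is one of these, and $a$ takes one of $O(1)$ values modulo $v$. As $L(D-v)$ has bounded dimension, this leaves $O(1)$ values of $a\in L(D)$. These places thus remove a proportion $O(q^{-H})$ of the forms.

Altogether, the forms with zeros everywhere locally have proportion at least $\beta-O(q^{-T})-O(q^{-H})$. Taking $T$ large, we obtain the theorem with $\varepsilon=\beta/2$. QED

**Remark.** For $n\ge4$, the weak Lefschetz theorem shows that these hypersurfaces are geometrically simply connected, and that the prime-to-$p$ part of their Brauer group comes from $K$ (compare the appendix by Colliot-Thélène to [P/V04]).

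**Remark.** We have not computed $d_0$, which depends on the integer $c$ given by Serre's vanishing theorem. The argument says nothing about the degrees $n+1<d<d_0$. It does not apply to number fields, since it rests on differentiating equation (4).
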